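# Non-free projective modules and exotic 2-complexes over surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the fundamental group of a closed surface $\Sigma$ with $\chi(\Sigma)<0$. We construct indecomposable stably free modules of arbitrarily large rank over $\mathbb ZG$, and over $kG$ for every field $k$. We realize the integral modules as second homotopy modules of explicit finite 2-complexes. These complexes are therefore not homotopy equivalent to a wedge of $\Sigma$ and 2-spheres. The construction transfers the Calogero–Moser functor of Berest and Chalykh from rings of differential operators to surface group rings.

## 1. Introduction

Throughout, $\Sigma$ is a closed connected surface, orientable or not, with $e:=-\chi(\Sigma)\ge 1$, and $G=\pi_1\Sigma$. A module $M$ over a group ring $R$ is *stably free of rank $d$* if $M\oplus R^j\cong R^{d+j}$ for some $j$. We consider two questions.

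1. Is every finitely generated projective module over $\mathbb ZG$, or over $kG$, free?
2. Is every finite 2-complex with fundamental group $G$ *standard*, that is, homotopy equivalent to $\Sigma\vee S^2\vee\dots\vee S^2$?

### Previous results

For the torus both answers are yes, by the Quillen–Suslin theorem and Swan's Laurent polynomial version of it. For the Klein bottle both are no. The non-standard complex in that case is due to Mannan [M], who also raises the question for general surfaces.

When $\chi(\Sigma)<0$, the following was known.

- Finitely generated projective $\mathbb ZG$-modules are stably free (Choo [C]).
- The algebra $kG$ is a Sylvester domain if and only if its stably free modules are free (Henneke and López-Álvarez [HL]). They record as open whether this holds for $\mathbb CG$.
- Complexes with two 2-cells are standard when the genus is very large (Avramidi [A]).
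- More generally, suppose $G$ acts on a 1-hyperbolic space with displacement greater than $100\log_2((N+1)!)$. Then $N$-generated ideals of $kG$ are free, and presentations of $G$ with at most $N$ relators are standard (Avramidi and Delzant [AD]).

For general groups, Nicholson [N] solved Problem D5 of Wall's list. For each $d\ge2$ he found non-free stably free modules of rank $d$, and 2-complexes with Euler characteristic $d$ above the minimum that do not split off a 2-sphere. His group is a free product of $d$ trefoil groups, so it depends on $d$. His single group with non-free stably free modules of all ranks is infinitely generated. In the closing problem list of [N] (Problems 3 and 4 in an earlier arXiv version), he asks whether one *finitely presented* group can have

3. non-free stably free modules of infinitely many ranks over its integral group ring;
4. homotopically distinct finite 2-complexes at infinitely many Euler characteristics.

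### New results

We answer questions 1 and 2 negatively for every $\Sigma$ with $\chi(\Sigma)<0$, and questions 3 and 4 positively.

**Theorem A.** *Let $n\ge2$ if $\Sigma$ is orientable, and $n\ge1$ otherwise. Put $d=en+1$. There are infinitely many homotopy types of finite 2-complexes $X$ with $\pi_1X\cong G$ such that:*

1. *$X\vee S^2\simeq\Sigma\vee\bigvee_{d+1}S^2$. Hence $\chi(X)=\chi(\Sigma)+d$ and $\pi_2X\oplus\mathbb ZG\cong(\mathbb ZG)^{d+1}$.*
2. *$\pi_2X$ is an indecomposable $\mathbb ZG$-module. Hence it is not free, and $X\not\simeq X'\vee S^2$ for every complex $X'$.*

**Theorem B.** *For every field $k$ and every $n\ge3$, there is an indecomposable stably free $kG$-module of rank $en+1$. In particular, $kG$ is not a Sylvester domain.*

Together with [M], Theorem A shows that the torus is the only closed aspherical surface over which all finite 2-complexes are standard. The case $e=1$ shows that the single group $\langle a,b,c\mid a^2b^2c^2\rangle$ solves Wall's Problem D5 for all $d\geq 2$ at once.

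For an example, write $y^x=x^{-1}yx$ and $[a,b]=aba^{-1}b^{-1}$. Then
$$\langle s,t,a,b,y,z\mid st=[a,b]ts,\ y^s=z,\ z^s=y^6,\ y^t=y,\ y^a=y,\ z^a=zy,\ y^b=y^2,\ z^b=z\rangle$$
presents the genus two surface group, and its $\pi_2$ is indecomposable of rank 5.

### Method

Berest and Chalykh [BC] obtain the ideals of a ring $\mathcal D$ of differential operators on a curve as follows. They enlarge $\mathcal D$ to an algebra $\Pi\twoheadrightarrow\mathcal D$. They take finite-dimensional simple $\Pi$-modules $V$ on which the defining relation of $\mathcal D$ fails by an operator of rank one. Then $\operatorname{Tor}_1^\Pi(\mathcal D,V)$ is a projective $\mathcal D$-module, and its leading symbols form a module of rank one.

We apply this recipe to the surface relation. The resulting modules have large rank, but their "leading terms" are still one-dimensional, and this forces indecomposability.

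To find leading terms we use extremal points of hyperbolic balls, an idea from Delzant's work on zero divisors [D]. The additional step is to move the puncture until two leading terms meet. A multiplicative Calogero–Moser correspondence for the quantum torus appears in [BRT]. The proofs below use only standard topology and hyperbolic geometry.

## 2. The modules

Let $k$ be a field and $R=kG$. Let $\Sigma^\circ$ be $\Sigma$ minus an open disc. The group $\Phi=\pi_1\Sigma^\circ$ is free on a set $\mathcal X$ of $e+2$ generators, and $G=\Phi/\langle\!\langle r\rangle\!\rangle$, where $r$ is the boundary word.

A *Calogero–Moser representation* is a finite-dimensional irreducible right $k\Phi$-module $V$ such that the operator $T$ by which $r$ acts satisfies
$$\operatorname{rank}(T-1)=1.$$
Put $n=\dim V$. The dual $V^*$ is again a Calogero–Moser representation. Let $L$ and $L^*$ be the corresponding local systems on $\Sigma^\circ$.

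Let $Y$ be the preimage of $\Sigma^\circ$ in the universal cover of $\Sigma$. It is a plane with a free $G$-orbit of discs removed, and we fix an orientation of it. Define left $R$-modules
$$K=H_1(Y;L),\qquad P=H_1(\partial Y;L),\qquad M=M_V=\operatorname{coker}(P\to K).$$
Thus $K=\operatorname{Tor}_1^{k\Phi}(kG,V)$, with $V$ turned into a left module. We call classes in the image of $P$ *peripheral*. Put $M'=M_{V^*}$.

A peripheral cycle can be made disjoint from any given cycle. So the intersection pairing of twisted cycles descends to a $k$-bilinear pairing
$$\langle\ ,\ \rangle:M\times M'\to k,\qquad \langle gu,gu'\rangle=\pm\langle u,u'\rangle\quad(g\in G).$$

**Theorem C.** *The module $M_V$ is stably free of rank $en+1$, and every nonzero homomorphism $M_V\to R$ is injective. In particular, $M_V$ is indecomposable.*

The surface $Y$ deformation retracts equivariantly onto the Cayley graph of $(G,\mathcal X)$. So $H_*(Y;L)$ is computed by the complex of free $R$-modules
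$$\partial:C_1=R\otimes V^{\mathcal X}\longrightarrow C_0=R\otimes V,\qquad \partial[v,x]=x\otimes vx-1\otimes v.\tag{1}$$
Here $[v,x]$ is the edge from $1$ to $x$ with initial coefficient $v$.

Let $\tau:R\to k$ take the coefficient of the identity.

**Lemma 1.** *The module $M$ is stably free of rank $en+1$. For every $R$-linear map $f:M\to R$ there is $u'\in M'$ such that $\tau f(u)=\langle u,u'\rangle$ for all $u\in M$.*

*Proof.* The space $H_0(Y;L)$ is the largest quotient $\Phi$-module of $V$ on which $r$ acts trivially. It vanishes because $V$ is irreducible and $T\ne1$. Likewise $H_0(Y;L^*)=0$. Hence (1) is split surjective, and $K$ is stably free of rank $(e+1)n$. Also
$$P\cong R\otimes\ker(T-1)\cong R^{n-1}.$$

Write $N^\dagger=\operatorname{Hom}_R(N,R)$. Composition with $\tau$ identifies $C_*^\dagger$ with the finitely supported cochains with coefficients in $L^*$. Since (1) splits, $H^1_c(Y;L^*)=K^\dagger$. Working circle by circle gives $H^1_c(\partial Y;L^*)=P^\dagger$.

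By Poincaré–Lefschetz duality, $H^i_c(Y,\partial Y;L^*)\cong H_{2-i}(Y;L^*)$. The exact sequence of the pair therefore reads
$$H_1(Y;L^*)\longrightarrow K^\dagger\longrightarrow P^\dagger\longrightarrow H_0(Y;L^*)=0,$$
where the first map is given by the intersection pairing.

Thus $P\to K$ is a map of finitely generated projectives whose dual is surjective, so it is split injective. Its cokernel $M$ is stably free of rank $(e+1)n-(n-1)=en+1$. Exactness at $K^\dagger$ gives the second assertion. ∎

The main point is the following proposition, proved in §4.

**Proposition 2.** *If $u\in M$ and $u'\in M'$ are nonzero, then $\langle gu,u'\rangle\neq0$ for some $g\in G$.*

*Proof of Theorem C.* Let $f:M\to R$ be nonzero. Then $\tau f\ne0$, so the class $u'$ given by Lemma 1 is nonzero. For any $u\ne0$, Proposition 2 gives $g$ with
$$\tau(gf(u))=\langle gu,u'\rangle\ne0.$$
Hence $f$ is injective.

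Suppose $M=M_1\oplus M_2$ with $M_1\ne0$. The projective module $M_1$ has a nonzero homomorphism to $R$. Its extension by zero on $M_2$ is injective, so $M_2=0$. ∎

## 3. Two geometric lemmas

**Lemma 3.** *The surface $\Sigma$ has a hyperbolic metric whose shortest closed geodesic has length $\ell$ with $\cosh\ell>3$.*

*Proof.* Let $N_3$ be the closed surface with $\chi=-1$. Every $\Sigma$ covers $N_3$. Indeed, the orientable surfaces cover the genus two surface, which is the orientation cover of $N_3$. The non-orientable surfaces arise as cyclic covers of $N_3=T^2\#\mathbb{RP}^2$ in which the cross-cap lifts. So it suffices to treat $N_3$.

Take a right-angled hexagon with three alternate sides of length $\alpha$, where $\cosh\alpha=13/4$. The other three sides, the *seams*, have a common length $\delta$. Let $h$ be the distance between opposite sides. The hexagon and pentagon formulas give
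$$\cosh\delta=\frac{\cosh\alpha}{\cosh\alpha-1}=\frac{13}9,\qquad \cosh2\delta=\frac{257}{81}>3,\qquad \cosh h=\sinh\alpha\,\sinh\delta>3.$$
Double the hexagon along its seams to obtain a pair of pants. Identify antipodal points on each boundary circle. This gives a hyperbolic metric on $N_3$, in which the three circles become *core* geodesics of length $\alpha$.

A closed geodesic disjoint from the cores crosses a hexagon from one seam to another, so it has length at least $\alpha$.

A closed geodesic that crosses the cores is cut by them into geodesic arcs in the pair of pants. An arc joining two different boundary circles has length at least $\delta$. An arc joining a circle to itself is essential, so it meets the opposite seam and has length at least $h$. Either there is an arc of the second kind, or there are at least two of the first kind.

Thus $\ell\ge\min(\alpha,2\delta,h)$. ∎

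Fix such a metric. Then $G$ acts on the hyperbolic plane $\mathbb H$, and distinct points of any orbit are at distance at least $\ell$. Define $\theta$ by $\cos\theta=\tanh(\ell/2)$. Since $\cosh\ell>3$, we have $\cos^2\theta>1/2$, so
$$2\theta<90^\circ.\tag{2}$$

**Lemma 4.** *Let $z\ne z'$ lie in one orbit, and suppose $\operatorname{dist}(o,z')\le\operatorname{dist}(o,z)$ for a point $o\in\mathbb H$. Then the angle at $z$ between the directions to $o$ and to $z'$ is at most $\theta$.*

*Proof.* Call the angle $\psi$. Put $\lambda=\operatorname{dist}(o,z)>0$ and $\mu=\operatorname{dist}(z,z')\ge\ell$. The law of cosines gives
$$\cosh\lambda\cosh\mu-\sinh\lambda\sinh\mu\cos\psi\le\cosh\lambda.$$
Hence $\cos\psi\ge\coth\lambda\,\tanh(\mu/2)\ge\cos\theta$. ∎

## 4. Proof of Proposition 2

### Moving the puncture

We replace the removed discs by punctures. For $p\in\mathbb H$ put $Y_p=\mathbb H\setminus Gp$. Peripheral classes are now spanned by small circles around punctures, with monodromy-invariant coefficients.

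Let
$$\mathcal Y=\{(p,z)\in\mathbb H\times\mathbb H: z\notin Gp\},$$
with $G$ acting on $z$. The projection $\mathcal Y/G\to\mathbb H$ is a fibre bundle over a contractible base, and its fibre is the once-punctured surface. So $L$ and $L^*$ extend from one fibre to $\mathcal Y/G$, and we obtain $R$-linear identifications
$$H_1(Y_p;L)=H_1(\mathcal Y;L)\qquad\text{for all }p.$$
The same holds for $L^*$.

These identifications have a concrete description. Given $p$ and $p'$, push the puncture along the projection of the geodesic from $p$ to $p'$ at unit speed, using a time-dependent vector field on $\Sigma$ of norm at most 1. The flow lifts to an equivariant isotopy of $\mathbb H$. The final diffeomorphism $Y_p\to Y_{p'}$ induces the identification, and it moves every point by at most $\operatorname{dist}(p,p')$.

In particular, the identifications preserve peripheral classes and intersection numbers. We may therefore compute $M$, $M'$ and their pairing at any $p$.

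### Carriers

We use the following standard fact.

$(*)$ If $W\subset U$ are open topological discs containing a finite set $S$, then $W\setminus S\to U\setminus S$ is a homotopy equivalence.

Call $S\subset Gp$ *convex* if $S=U\cap Gp$ for some bounded convex open set $U\subset\mathbb H$. Say that such an $S$ *carries* $u\in M$ if $u$ is represented by a cycle in $U\setminus S$. This does not depend on $U$: apply $(*)$ to the intersection of two choices. We use the same terms for $M'$.

A carrier of a nonzero element has at least two points, because every class in a disc with at most one puncture is peripheral. Carriers are finite, so each contains a carrier that is minimal under inclusion.

The next lemma is where the rank one condition is essential.

**Lemma 5.** *Let $S,S'\subset Gp$ be minimal carriers of nonzero elements $u\in M$ and $u'\in M'$, with $p\in S\cap S'$. Suppose that a geodesic through $p$ divides $\mathbb H$ into open half-planes $Q$ and $Q'$, with $S\setminus\{p\}\subset Q$ and $S'\setminus\{p\}\subset Q'$. Then $\langle u,u'\rangle\ne0$.*

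*Proof.* In this proof $T$ denotes the local monodromy around $p$. Write $S=U\cap Gp$ with $U$ bounded, convex and open. Let $D\subset U$ be a small round disc centred at $p$ containing no other puncture, and choose $z_0\in D\cap Q$.

The set $W=(U\cap Q)\cup D$ is open and star-shaped about $z_0$, so it is a disc. It contains $S$. By $(*)$, $u$ is represented in $W\setminus S$.

The open sets $(U\cap Q)\setminus S$ and $D\setminus\{p\}$ cover $W\setminus S$ and meet in a half-disc. So $W\setminus S$ is homotopy equivalent to the wedge, at $z_0$, of $(U\cap Q)\setminus S$ and a loop around $p$. We can therefore represent $u$ by a cycle
$$\beta+\sigma+\gamma,$$
where:

- $\beta$ is a 1-chain in $(U\cap Q)\setminus S$;
- $\gamma$ is a small circle centred at $p$, starting and ending on the segment from $p$ to $z_0$, with some initial coefficient $v$;
- $\sigma$ is the radial segment from that circle to $z_0$, with coefficient $v(T-1)$.

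The radius of $\gamma$ can be made arbitrarily small without changing $\beta$.

Suppose $v(T-1)=0$. Then $\gamma$ is a peripheral cycle and $\beta$ is a cycle representing $u$. The convex set $S\setminus\{p\}=(U\cap Q)\cap Gp$ would carry $u$, contrary to minimality. Hence the coefficient on $\sigma$ is nonzero, and it *spans* the line $\operatorname{im}(T-1)$.

Represent $u'$ in the same way as $\beta'+\sigma'+\gamma'$, with $\beta'$ and $\sigma'$ in $Q'$. By the same argument, the covector on $\gamma'$ is not fixed by the monodromy. Equivalently, it does not vanish on $\operatorname{im}(T-1)$. Both properties persist under parallel transport near $p$, since $\operatorname{im}(T-1)$ is a local subsystem there.

Give $\gamma$ radius $\varepsilon$ and $\gamma'$ radius $2\varepsilon$, with $\varepsilon$ so small that the disc of radius $3\varepsilon$ about $p$ misses $\beta$, $\beta'$ and both base points. The two cycles then meet in exactly one point, where $\sigma$ crosses $\gamma'$ transversally. The contribution of this point is, up to sign, the covector on $\gamma'$ evaluated on the vector on $\sigma$. This is nonzero. ∎

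### Choosing the puncture

Let $u\in M$ and $u'\in M'$ be nonzero, and fix $o\in\mathbb H$. Define
$$\rho(p)=\inf\{\lambda: u\text{ is represented by a cycle in }B(o,\lambda)\setminus Gp\}.$$
The isotopies above show that $\rho$ is 1-Lipschitz. If a convex set $S=U\cap Gp$ carries $u$, then intersecting $U$ with balls about $o$ shows that
$$\rho(p)\le\max_{z\in S}\operatorname{dist}(o,z).\tag{3}$$

By (2) we can choose $\kappa$ with $0<\kappa<\cos2\theta$. The function
$$F(p)=\rho(p)+\kappa\operatorname{dist}(o,p)$$
is continuous and tends to infinity with $\operatorname{dist}(o,p)$. **Choose $p$ to minimize $F$.**

*A carrier for $u'$.* Take a minimal carrier $S'\subset Gp$ of $u'$, and a point of $S'$ farthest from $o$. We are free to replace $u'$ by a $G$-translate, so we translate this point to $p$. By Lemma 4, there is then a unit tangent vector $\xi$ at $p$ such that every direction from $p$ to $S'\setminus\{p\}$ is within angle $\theta$ of $\xi$.

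*A carrier for $u$.* Since $Gp$ is discrete, the orbit points in the closed ball of radius $\rho(p)$ about $o$ are exactly those in a slightly larger open ball. They form a convex set that carries $u$. Choose a minimal carrier $S=Ap$ inside it, where $A\subset G$ is finite.

Equality holds in (3) for this $S$, and $\rho(p)>0$ because $|S|\ge2$. Put
$$E=\{g\in A:\operatorname{dist}(o,gp)=\rho(p)\}.$$
For $g\in E$, let $\eta_g$ be the unit tangent vector at $p$ pointing to $g^{-1}o$.

**Claim.** *Some $g\in E$ satisfies $\angle(\eta_g,\xi)>2\theta$.*

Choose a bounded convex open set $U\supset S$ whose closure contains no other point of $Gp$. Choose a cycle in $U\setminus S$ representing $u$. For $p'$ near $p$ we have $U\cap Gp'=Ap'$. The cycle has compact support, so it avoids the moving punctures and still represents $u$ at $p'$. By (3),
$$\rho(p')\le\max_{g\in A}\operatorname{dist}(g^{-1}o,p')\qquad\text{for }p'\text{ near }p,$$
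with equality at $p'=p$.

Suppose the claim is false. Move $p'$ away from $p$ at unit speed in direction $\xi$. For $g\in E$, the corresponding term of the maximum has initial derivative
$$-\cos\angle(\eta_g,\xi)\le-\cos2\theta<-\kappa.$$
The terms with $g\in A\setminus E$ start strictly below $\rho(p)$. The function $\kappa\operatorname{dist}(o,p')$ increases at rate at most $\kappa$. So $F(p')<F(p)$ after a short time. This contradiction proves the claim.

Take $g$ as in the claim. Then $g^{-1}S$ is a minimal carrier of $g^{-1}u$, and $p$ is one of its points farthest from $g^{-1}o$. By Lemma 4, every direction from $p$ to $g^{-1}S\setminus\{p\}$ is within $\theta$ of $\eta_g$.

Since $\angle(\eta_g,\xi)>2\theta$, these directions are strictly closer to $\eta_g$ than to $\xi$. The reverse holds for the directions to $S'\setminus\{p\}$. So the geodesic through $p$ perpendicular to $\eta_g-\xi$ strictly separates $g^{-1}S\setminus\{p\}$ from $S'\setminus\{p\}$.

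Lemma 5 now gives $\langle g^{-1}u,u'\rangle\ne0$. This proves Proposition 2, and with it Theorem C. ∎

## 5. The 2-complexes

Write $\Sigma$ as the connected sum of a torus and another surface. We may then take
$$\mathcal X=\{s,t,x_1,\dots,x_e\},\qquad r=wtst^{-1}s^{-1}.$$
Here $w=[x_1,x_2]\cdots[x_{e-1},x_e]$ if $\Sigma$ is orientable, and $w=x_1^2\cdots x_e^2$ otherwise. The surface relation reads $st=wts$. Put $a=x_1$ and $b=x_2$ in the orientable case, and $c=x_1$ in the non-orientable case.

Let $n$ be as in Theorem A and let $q\ge1$ be an integer. **If $n\le2$, assume that $6\mid q$.** For each $x\in\mathcal X$, define an endomorphism $\varphi_x$ of the free group on $y_1,\dots,y_n$ as follows.

- In all cases, $\varphi_s(y_j)=y_{j+1}$ for $j<n$, and $\varphi_s(y_n)=y_1^q$.
- If $\Sigma$ is orientable, $\varphi_a(y_n)=y_ny_{n-1}$ and $\varphi_b(y_{n-1})=y_{n-1}y_1$.
- If $\Sigma$ is non-orientable and $n\ge3$, then $\varphi_c$ swaps $y_{n-2}$ and $y_{n-1}$, and $\varphi_c(y_n)=y_ny_{n-1}$.
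- If $\Sigma$ is non-orientable and $n\le2$, then $\varphi_c(y_n)=y_ny_1$.

Every value not listed is $\varphi_x(y_j)=y_j$. In particular, $\varphi_t$ is the identity.

Let $X=X_{n,q}$ be the presentation complex with generators $\mathcal X\cup\{y_1,\dots,y_n\}$, the relation $r=1$, and the relations
$$y_j^x=\varphi_x(y_j)\quad\text{for all pairs }(j,x)\textbf{ except }(2,t),\dots,(n,t).\tag{4}$$
There are $(e+1)n+1$ relations in (4).

**Lemma 6.** *Every $y_j$ is trivial in $\pi_1X$, so $\pi_1X=G$. Moreover, $X\vee S^2\simeq\Sigma\vee\bigvee_{en+2}S^2$.*

*Proof.* For $j<n$, the relations give $y_j^{ab}=y_j^{ba}$ in the orientable case, and $y_j^{c^2}=y_j$ in the non-orientable case. The remaining $x_i$ commute with every $y_j$. Hence $y_j^w=y_j$ for $j<n$.

We are given $y_1^t=y_1$. If $j<n$ and $y_j^t=y_j$, then
$$y_{j+1}^t=y_j^{st}=y_j^{wts}=y_j^s=y_{j+1}.$$
So $t$ commutes with every $y_j$. It follows that
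$$y_n^{wts}=y_n^{st}=(y_1^q)^t=y_n^s,$$
and hence $y_n^w=y_n$. There are now three cases.

- *Orientable.* We get $y_ny_{n-1}y_1=y_n^{ab}=y_n^{ba}=y_ny_{n-1}$, so $y_1=1$.
- *Non-orientable, $n\ge3$.* We get $y_n=y_n^{c^2}=y_ny_{n-1}y_{n-2}$, so $y_{n-1}y_{n-2}=1$. Conjugating by $s$ gives $y_ny_{n-1}=1$, that is, $y_n^c=1$.
- *Non-orientable, $n\le2$.* The equation $y_n^{c^2}=y_n$ gives $y_1^2=1$ if $n=2$, and $y_1^3=1$ if $n=1$. Thus $y_n^s=y_1^q=1$.

The $y_j$ are all conjugate, so they are all trivial.

Attach a 2-cell to $X$ along the null-homotopic loop $y_1$. The result is homotopy equivalent to $X\vee S^2$. Consider the subcomplex formed by the 1-skeleton, the cell $r$, the new cell, and the cells $(j,s)$ with $j<n$. It collapses to $\Sigma$, by removing $y_n,y_{n-1},\dots,y_1$ in turn. The remaining $(e+1)n+1-(n-1)=en+2$ cells are attached along loops that are null-homotopic in this subcomplex. ∎

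**Lemma 7.** *Let $k$ be a field. If $q\ne0$ in $k$, then $\pi_2X\otimes k\cong M_V$ for an $n$-dimensional Calogero–Moser representation $V$. If $q=0$ in $k$, then $\pi_2X\otimes k$ is a free $kG$-module.*

*Proof.* Let $V$ have basis $v_1,\dots,v_n$, and let $v_jx$ be the abelianization of $\varphi_x(y_j)$. Formula (1) defines $\partial:C_1\to C_0$ whether or not these operators are invertible. Let $C_1^\circ\subset C_1$ be the free submodule spanned by the $[v_j,x]$ for which $(j,x)$ occurs in (4).

Since all $y_j$ are trivial in $G$, the lift of the relator $x\varphi_x(y_j)x^{-1}y_j^{-1}$ to the universal cover $\widetilde X$ has cellular boundary $x\otimes v_jx-1\otimes v_j$. Here $v_j$ stands for the edge $y_j$, and the two $x$-edges cancel. The lifts of the cell $r$ involve only $\mathcal X$-edges, and their boundaries are independent because $\Sigma$ is aspherical. By the Hurewicz and universal coefficient theorems,
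$$\pi_2X\otimes k=H_2(\widetilde X;k)=\ker(\partial|_{C_1^\circ}).\tag{5}$$

*The case $q=0$ in $k$.* We have
$$\partial[v_n,s]=-1\otimes v_n,\qquad \partial[v_j,s]=s\otimes v_{j+1}-1\otimes v_j\quad(j<n).$$
These elements form a basis of $C_0$. So the kernel in (5) projects isomorphically onto the span of the other basis elements of $C_1^\circ$, and it is free.

*The case $q\ne0$ in $k$.* The operators have determinant $\pm1$ or $\pm q$, or possibly $2$ when $n\le2$. All are invertible, so $V$ is a right $\Phi$-module.

Since $t$ acts trivially, $T$ is the action of $w$. The computations in Lemma 6 show that $T$ fixes $v_1,\dots,v_{n-1}$. They also show that $v_n(T-1)=v_{n-1}+v_{n-2}$ in the non-orientable case with $n\ge3$. In the other cases $v_n(T-1)$ is a nonzero multiple of $v_1$. Thus $\operatorname{rank}(T-1)=1$.

To prove irreducibility, let $V_0\subset V$ be a nonzero submodule. Applying a suitable power of $s$ to a nonzero vector, we find a vector in $V_0$ with nonzero $v_n$-coordinate. Hence $V_0$ contains $v_n(T-1)$. In the non-orientable case with $n\geq3$, it then contains
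$$(v_{n-1}+v_{n-2})s=v_n+v_{n-1}=v_nc,$$
and hence $v_n$. In the other cases it contains $v_1$. Applying powers of $s$ gives $V_0=V$.

It remains to compare (5) with $M_V=K/P$. The submodule $P\subset K=\ker\partial$ has a basis consisting of the loop $r$ with initial coefficient $v_j$, for $1\le j<n$. This cycle is the path $wts$ minus the path $st$, and its $t$-edges are
$$w[v_j,t]-s[v_{j+1},t].$$
The quotient $C_1/C_1^\circ$ has basis $[v_2,t],\dots,[v_n,t]$. So the map $P\to C_1/C_1^\circ$ has a triangular matrix whose diagonal entries are the unit $-s$. It is therefore an isomorphism, and
$$K=P\oplus(K\cap C_1^\circ).$$
By (5), $\pi_2X\otimes k\cong K/P=M_V$. ∎

**Proof of Theorem B.** For $n\ge3$ take $q=1$. Lemma 7 provides an $n$-dimensional Calogero–Moser representation over every field, and Theorem C applies. An indecomposable module of rank greater than one is not free. Finitely generated projective modules over a Sylvester domain are free [DS], so $kG$ is not a Sylvester domain. ∎

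**Proof of Theorem A.** Part 1 holds for every $X_{n,q}$ by Lemma 6.

By Lemma 7 and Theorem C, $\pi_2X\otimes\mathbb Q$ is indecomposable. Since $\pi_2X$ is torsion-free, it too is indecomposable. Its rank is $d\ge2$, so it has no summand isomorphic to $\mathbb ZG$. A wedge summand $S^2$ would give such a summand. This proves part 2.

To distinguish the complexes we reduce modulo primes, a device used by Berridge and Dunwoody [BD] for the trefoil group. Take $q=6\lambda$, where $\lambda\ge5$ is prime. For a prime $\mu\ge5$, Lemma 7 and Theorem C show that $\pi_2X_{n,6\lambda}\otimes\mathbb F_\mu$ is free if and only if $\mu=\lambda$. Freeness is unaffected by automorphisms of $G$. Hence the complexes $X_{n,6\lambda}$ are pairwise not homotopy equivalent. ∎

**Remark.** In [BC] the Calogero–Moser construction accounts for all ideals of $\mathcal D$. We do not prove the analogous classification here. It is natural to ask whether every non-free finitely generated projective $kG$-module is some $M_V$, with $V$ unique up to pushing the puncture around loops in $\Sigma$.
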